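\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\title{Filling areas and $2$-systoles of mean convex domains\\ in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\,\llcorner\,}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}

\begin{document}
\maketitle

\begin{abstract}
Let $K\subset\R^n$ be a compact domain whose boundary has mean curvature at least one. We show that every arc in $K$ with endpoints on $\partial K$ can be pushed into $\partial K$ across an area of at most $C(n)$ times its length. It follows that $\pi_2(K,\partial K)$ is generated by discs of area at most $C(n)$. This bounds the homotopical, integral and mod $p$ relative $2$-systoles of mean convex Euclidean domains in every dimension, with no assumption on the topology beyond the nontriviality of the group in question.
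\end{abstract}

\section{Introduction}

Let $K\subset \R^n$, $n\geq 3$, be a compact connected domain with smooth boundary. We write $\nu$ for the outward unit normal, $H=\dv_{\partial K}\nu$ for the mean curvature, and $d$ for the distance to $\partial K$. An \emph{arc} is a Lipschitz curve in $K$ with both endpoints on $\partial K$. If $H>0$, then the classical argument of Frankel and Lawson \cite{Frankel,Lawson} shows that every arc is homotopic into $\partial K$. Thus the topology of the pair $(K,\partial K)$ begins in degree two.

Gromov has advocated that domains with $H\geq1$, like manifolds with scalar curvature at least one, should be small in two directions \cite{Gromov_mean,Gromov_four}; for results on the Urysohn width see \cite{WangZhu,OpenAI}. The systolic form of this problem asks whether topology in degree two must be carried by surfaces of universally bounded area.

In dimension three the answer is known, by Bray-Brendle-Neves \cite{BBN} for closed manifolds, and by Ambrozio \cite{Ambrozio} and Longa \cite{Longa} for manifolds with mean convex boundary. In higher dimensions one can reach a surface by slicing with hypersurfaces, provided that there is enough toral or band-like structure to slice along \cite{Zhu,Richard,WangXie}. In the case with boundary, Barbosa-Conrado \cite{BC} do this for manifolds that map with nonzero degree to $D^2\times T^{n-2}$. Dirac operator methods apply to other topologies \cite{Stryker,CHZ}, but they estimate the stable systole, which can be much smaller than the area of any nontrivial integral cycle. To our knowledge, for $n\geq4$ the problem was open for mean convex domains in $\R^n$, even for those diffeomorphic to $S^{n-2}\times D^2$.

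Here we solve it for all mean convex Euclidean domains. The main step is a quantitative version of the Frankel-Lawson theorem. For an arc $\sigma$, let $\Fill(\sigma)$ be the infimum of the areas, counted with multiplicity, of Lipschitz discs in $K$ whose boundary consists of $\sigma$ and a curve in $\partial K$. We denote length by $L$.

\begin{theorem}[Filling estimate]\label{thm_fill}
There is a constant $C=C(n)<\infty$ such that if $H\geq 1$, then every arc $\sigma$ satisfies
\begin{equation}\label{eq_fill}
\Fill(\sigma)\leq C\int_\sigma \sqrt{d\,(1+|\log d|)}\,ds .
\end{equation}
In particular, after increasing $C$, and with $L=L(\sigma)$,
\begin{equation}\label{eq_fill2}
\Fill(\sigma)\leq C\min\Big\{L,\; L^{3/2}\sqrt{1+|\log L|}\Big\}.
\end{equation}
\end{theorem}

The exponent $3/2$ cannot be increased, see Remark \ref{rem_sharp}. Linear filling inequalities with a constant that depends on the underlying set hold in great generality \cite{DePauwHardt}. The content of Theorem \ref{thm_fill} is that the constant does not depend on the diameter, the topology or the second fundamental form. This uniformity gives our main result.

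\begin{theorem}[Small generators]\label{thm_discs}
There is a constant $C=C(n)<\infty$ such that if $H\geq1$, then $\pi_2(K,\partial K)$ is generated by Lipschitz discs $(D^2,\partial D^2)\to(K,\partial K)$ of area at most $C$.
\end{theorem}

\noindent\textbf{Applications.} The first consequence is a bound for compressing discs. For Euclidean domains, it removes the topological hypothesis from the area bound in \cite{BC}, with a nonsharp constant.

\begin{corollary}[Compressing discs]\label{cor_compress}
If $H\geq1$, then the kernel of $\pi_1(\partial K)\to\pi_1(K)$ is generated by loops that bound discs in $K$ of area at most $C(n)$.
\end{corollary}

The second consequence is the systolic inequality in homology. Here $\mathrm{sys}_2(K,\partial K;G)$ is the infimum of the areas of the homologically nontrivial relative $2$-cycles with coefficients in $G$.

\begin{corollary}[Systolic inequality]\label{cor_sys}
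Let $G=\Z$ or $G=\Z/p\Z$. If $H>0$ and $H_2(K,\partial K;G)\neq0$, then
\begin{equation}
\mathrm{sys}_2(K,\partial K;G)\cdot\Big(\min_{\partial K}H\Big)^2\leq C(n).
\end{equation}
\end{corollary}

The third uses the superlinear part of \eqref{eq_fill2}, which prevents area minimizers from being long and thin.

\begin{corollary}[Small minimizers]\label{cor_min}
If $H\geq1$, then $H_2(K,\partial K;\Z)$ is generated by homologically area minimizing relative cycles whose area and Euclidean diameter are at most $C(n)$.
\end{corollary}

\begin{remark}
We do not obtain sharp constants, and we do not know whether the logarithm in \eqref{eq_fill} is needed. The proof uses translations, so it does not cover general Riemannian manifolds with boundary.
\end{remark}

\noindent\textbf{Outline.} The Frankel-Lawson argument shows that the length of arcs has no nontrivial local minimum. It does not say how far an arc must travel before it becomes substantially shorter. Without an upper curvature bound, the second variation is only valid at an uncontrolled scale.

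We therefore turn the second variation into a statement about a divergence. Fix a polygonal curve $\gamma$ and consider its translates $\gamma+v$. The boundary $\partial K$ cuts chords out of each translate. To a chord with endpoints $x,y$ we attach the vector
\[
V=\nu(x)+\nu(y).
\]
Translating in the direction $V$ shortens the chord at rate at least $|V|^2$. As a function of $v$, the vector $V$ has divergence $H(x)+H(y)\geq2$. So this motion expands volume exponentially, while Euclidean space has only polynomial volume growth, and hence few chords can be hard to fill. Chords split and merge as $v$ varies, but the resulting jump terms have a favorable sign because $\Fill$ is subadditive. Integration by parts over spaces of chords is classical, going back to the identities of Pleijel and Ambartzumian \cite{Ambartzumian}; here the integrand is a function of the filling area.

After some preliminaries in Section \ref{sec_prelim}, we carry this out in Section \ref{sec_chords} and obtain a Gaussian tail bound. In Section \ref{sec_arcs} we break an arbitrary arc into random chords, by shooting rays at the boundary, and prove Theorem \ref{thm_fill}. The remaining statements are derived in Section \ref{sec_discs}.

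Throughout, $C$ and $c$ denote positive constants that depend only on $n$, whereas $C_K$ may depend on $K$.

\section{Basic properties of the filling area}\label{sec_prelim}

From now on we assume $H\geq1$. In this section we collect the soft facts that will be needed.

If $z\in\partial K$ is a nearest boundary point to $p\in \Int K$, then all principal curvatures at $z$ are at most $1/d(p)$. Hence
\begin{equation}\label{eq_inradius}
d\leq n-1\quad\text{on }K.
\end{equation}
The function $\varphi(t)=\sqrt{t(1+|\log t|)}$, with $\varphi(0)=0$, is continuous and increasing, and satisfies $\varphi(4t)\leq C\varphi(t)$. Since $d\leq\min\{L(\sigma),n-1\}$ along any arc $\sigma$, estimate \eqref{eq_fill} implies \eqref{eq_fill2}.

The filling area is unchanged by reparametrization and by inserting backtracking paths, since these operations are homotopies of zero area.

\begin{lemma}\label{lem_basic}
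The filling area is finite and has the following properties.
\begin{enumerate}
\item If $\sigma$ is the concatenation of arcs $\sigma_1,\ldots,\sigma_k$, then $\Fill(\sigma)\leq\sum_j\Fill(\sigma_j)$.
\item If $\sigma_0$ and $\sigma_1$ are joined by a Lipschitz homotopy through arcs of area $A$, then $|\Fill(\sigma_0)-\Fill(\sigma_1)|\leq A$.
\item There is $\delta_K>0$ such that any arcs $\sigma_0,\sigma_1:[0,1]\to K$ with $\eps=\sup|\sigma_0-\sigma_1|\leq\delta_K$ satisfy
\[
|\Fill(\sigma_0)-\Fill(\sigma_1)|\leq C_K\,\eps\,\big(L(\sigma_0)+L(\sigma_1)\big).
\]
In particular, $\Fill(\sigma)\leq C_KL(\sigma)^2$ if $L(\sigma)\leq\delta_K$, and $\Fill$ is bounded on arcs of bounded length.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an auxiliary Riemannian metric on $K$ that is a product near $\partial K$. Its short geodesics join two $\eps$-close arcs by a homotopy through arcs, of area at most $C_K\eps(L(\sigma_0)+L(\sigma_1))$.

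For finiteness we recall the Frankel-Lawson argument. Suppose some arc is not homotopic into $\partial K$. By the previous paragraph and Arzel\`a-Ascoli there is a shortest such arc, and it has positive length. Its interior avoids $\partial K$, since otherwise one of two subarcs would be a shorter example. It is thus a segment meeting $\partial K$ orthogonally at its endpoints $x,y$. The length of the nearby parallel chords, as a function of the perpendicular displacement, has Laplacian $-H(x)-H(y)<0$ at the origin. This contradicts minimality.

Items 1 and 2 follow by gluing discs. The inequality in item 3 follows from item 2 and the first paragraph. The last two assertions follow by comparison with a constant arc and by Arzel\`a-Ascoli, respectively.
\end{proof}

We call $K$ \emph{algebraic} if $K=B\cap\{P\leq0\}$, where $B$ is a closed ball and $P$ is a polynomial with $P>0$ on $\partial B$ and $\nabla P\neq0$ on $B\cap\{P=0\}$. In this case $\partial K$ contains no segment, since $P$ would vanish on the whole line through it.

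\begin{lemma}\label{lem_alg}
It suffices to prove Theorem \ref{thm_fill} for algebraic domains.
\end{lemma}

\begin{proof}
Approximate a defining function of $K$ by a polynomial in $C^2$ on a large ball. This gives an algebraic domain with $H\geq\frac12$, which is the image of $K$ under a diffeomorphism of $\R^n$ that is $C^1$-close to the identity. Scaling by $\frac12$ restores $H\geq1$. The resulting map is $4$-bi-Lipschitz, so it changes both sides of \eqref{eq_fill} by bounded factors.
\end{proof}

\section{Averaged estimate for chords}\label{sec_chords}

In this section $K$ is algebraic, and $\gamma:[0,\ell]\to\R^n$ is a polygonal curve parametrized by arclength. By a \emph{vertex} we mean the parameter of a corner or of an endpoint of $\gamma$. For every $v\in\R^n$ the set
\[
S(v)=\{s\in[0,\ell]\,:\,\gamma(s)+v\in\partial K\}
\]
is finite. A \emph{chord} of $\gamma+v$ is its restriction to an interval $[a,b]$, where $a<b$ are consecutive points of $S(v)$ and $(a,b)$ is mapped into $\Int K$. Let $\mathcal C(v)$ be the set of these chords. For any arc $\sigma$ of positive length, with endpoints $x,y$, we put
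\begin{equation}
\rho(\sigma)=\frac{\Fill(\sigma)}{L(\sigma)},\qquad F(\sigma)=e^{\rho(\sigma)^2/\ell}-1,\qquad V(\sigma)=\nu(x)+\nu(y).
\end{equation}
The following inequality is the heart of the paper.

\begin{theorem}\label{thm_chords}
For every polygonal curve $\gamma$ we have
\begin{equation}
\int_{\R^n}\sum_{\sigma\in\mathcal C(v)}F(\sigma)\,e^{-|v|/4}\,dv\leq\frac12\int_{\R^n}e^{-|v|/4}\,dv .
\end{equation}
\end{theorem}

We will prove it by comparing the function and the vector field
\begin{equation}
f(v)=\sum_{\sigma\in\mathcal C(v)}F(\sigma),\qquad X(v)=\sum_{\sigma\in\mathcal C(v)}F(\sigma)V(\sigma).
\end{equation}
The number of chords is bounded in terms of $\deg P$ and the number of edges of $\gamma$, and $\rho$ is bounded on chords by Lemma \ref{lem_basic}. Thus $f$ and $X$ are bounded. They have compact support, and $|X|\leq2f$.

The set $\{(v,s):s\in S(v)\}$ is semialgebraic. By cell decomposition \cite[Ch.~2 and 9]{BCR}, $\R^n$ is a finite disjoint union of connected semialgebraic analytic submanifolds, called cells, with the following property. On each cell,
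\[
S(v)=\{s_1(v)<\ldots<s_N(v)\}
\]
for analytic functions $s_i$, and each $s_i$ is either identically equal to a vertex or never a vertex. By connectedness, the indices $i$ for which $[s_i,s_{i+1}]$ is a chord are the same throughout the cell.

Write $\nu_i=\nu(\gamma(s_i)+v)$. Differentiating the condition $\gamma(s_i(v))+v\in\partial K$ gives
\begin{equation}\label{eq_diff}
\langle\nu_i,e\rangle+\langle\nu_i,\gamma'(s_i)\rangle\,\partial_es_i=0\qquad\text{for all $e$ tangent to the cell},
\end{equation}
where the second term is absent if $s_i$ is a vertex.

\begin{proposition}\label{prop_open}
On each $n$-dimensional cell, $X$ is locally Lipschitz and satisfies $\dv X\geq\frac32f-\frac12$ almost everywhere.
\end{proposition}

\begin{proof}
Taking $e=\nu_i$ in \eqref{eq_diff}, we see that $s_i$ is not a vertex and that $\langle\nu_i,\gamma'(s_i)\rangle\neq0$. Therefore
\begin{equation}\label{eq_grads}
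\nabla s_i=-\frac{\nu_i}{\langle\nu_i,\gamma'(s_i)\rangle}.
\end{equation}
In particular, the differential of $v\mapsto\gamma(s_i(v))+v$ is the identity on $\nu_i^\perp$. Moreover, all derivatives of the unit vector $\nu_i$ are orthogonal to $\nu_i$. Computing the trace in an orthonormal basis that contains $\nu_i$, we find
\[
\dv\nu_i=H(\gamma(s_i)+v).
\]

Now let $\sigma=\sigma(v)$ be the chord over $[s_i,s_{i+1}]$, and let $L=s_{i+1}-s_i$. We have just shown that
\begin{equation}\label{eq_divV}
\dv V\geq2.
\end{equation}
The curve enters $K$ at $s_i$ and leaves it at $s_{i+1}$. Since $\langle V,\nu_i\rangle=\langle V,\nu_{i+1}\rangle=\frac12|V|^2$, equation \eqref{eq_grads} yields
\begin{equation}\label{eq_length}
\langle V,\nabla L\rangle=-\frac{|V|^2}{2}\left(\frac1{|\langle\nu_i,\gamma'(s_i)\rangle|}+\frac1{|\langle\nu_{i+1},\gamma'(s_{i+1})\rangle|}\right)\leq-|V|^2.
\end{equation}

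For a unit vector $e$, the chords $\sigma(v+te)$ form a homotopy through arcs. It is parametrized by $(s,t)\mapsto\gamma(s)+v+te$, which has Jacobian at most one, so its area is at most $\int L\,dt$. By Lemma \ref{lem_basic}, the function $\Fill(\sigma(v))$ is locally Lipschitz and $|\nabla\Fill|\leq L$. Together with \eqref{eq_length} this gives
\begin{equation}\label{eq_rho}
\langle V,\nabla\rho^2\rangle\geq-2\rho|V|+\frac{2\rho^2|V|^2}{L}\geq-\frac L2 .
\end{equation}
From \eqref{eq_divV}, \eqref{eq_rho} and $L\leq\ell$ we conclude that
\[
\dv(FV)\geq2F-(F+1)\frac{L}{2\ell}\geq\frac32F-\frac L{2\ell}.
\]
The lengths of the chords add up to at most $\ell$, so summing proves the proposition.
\end{proof}

Let $W$ be the union of the cells of dimension less than $n$. There is a closed semialgebraic set $W'\subset W$ of dimension at most $n-2$ such that, near each point of $W\setminus W'$, the set $W$ coincides with a single $(n-1)$-dimensional cell. We next determine the sign of the jump of $X$ across such a wall.

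\begin{proposition}\label{prop_wall}
Let $v_0\in W\setminus W'$, let $U$ be one of the two local sides of $W$ at $v_0$, and let $m$ be the unit normal of $W$ at $v_0$ that points out of $U$. Then the limit $X_U=\lim_{U\ni v\to v_0}X(v)$ exists, and
\begin{equation}\label{eq_wall}
\langle X_U,m\rangle\leq\langle X(v_0),m\rangle.
\end{equation}
\end{proposition}

\begin{proof}
The side $U$ lies in a single $n$-dimensional cell. For each of the functions $s_i$ of that cell, the set of cluster values as $U\ni v\to v_0$ is connected and is contained in the finite set $S(v_0)$. So each $s_i$ has a limit. Call a point of $S(v_0)$ \emph{lost} if it is not one of these limits. We claim that
\begin{equation}\label{eq_lost}
\nu(\gamma(s)+v_0)=m\qquad\text{whenever $s$ is a lost endpoint of a chord in $\mathcal C(v_0)$.}
\end{equation}

Indeed, a transverse intersection in the interior of an edge persists under small translations. Hence $s$ is a vertex or a point of tangency. In both cases, equation \eqref{eq_diff} for the $(n-1)$-dimensional cell through $v_0$ shows that $\nu(\gamma(s)+v_0)=\pm m$. Since $s$ is lost, it has a connected neighborhood in $[0,\ell]$ that is disjoint from $S(v)$ for all $v\in U$ close to $v_0$. This neighborhood contains an interior point of the given chord, so $\gamma+v$ maps it into $\Int K$ for such $v$. In particular, $\gamma(s)+v_0-tm\in\Int K$ for small $t>0$. This determines the sign and proves \eqref{eq_lost}.

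It follows that every $\tau\in\mathcal C(v_0)$ with a lost endpoint satisfies
\begin{equation}\label{eq_pos}
\langle V(\tau),m\rangle=1+\langle\nu',m\rangle\geq0,
\end{equation}
where $\nu'$ is the normal at its other endpoint.

Consider now a chord $\sigma(v)$ over $U$. If its length tends to zero as $v\to v_0$, then $F(\sigma(v))\to0$, because $\rho\leq C_KL$ for short arcs. Otherwise it converges to an arc $\sigma$, and $F(\sigma(v))V(\sigma(v))\to F(\sigma)V(\sigma)$ by Lemma \ref{lem_basic}. This proves that $X_U$ exists.

Each such limit arc $\sigma$ is a concatenation of chords $\tau_1,\ldots,\tau_k\in\mathcal C(v_0)$, and the points where they are joined are lost. We assert that
\begin{equation}\label{eq_split}
F(\sigma)\langle V(\sigma),m\rangle\leq\sum_{j=1}^kF(\tau_j)\langle V(\tau_j),m\rangle.
\end{equation}
For $k=1$ this is an equality. For $k\geq2$, let $x,y$ be the endpoints of $\sigma$. By \eqref{eq_lost}, each number $\langle V(\tau_j),m\rangle$ equals $1+\langle\nu(x),m\rangle$, $2$ or $1+\langle\nu(y),m\rangle$. All three are at least $\max\{0,\langle V(\sigma),m\rangle\}$. Since $\Fill$ is subadditive and $L$ is additive, we also have $\rho(\sigma)\leq\max_j\rho(\tau_j)$, and thus $F(\sigma)\leq\sum_jF(\tau_j)$. This proves \eqref{eq_split}.

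Different limit arcs consist of different chords of $\mathcal C(v_0)$. A chord of $\mathcal C(v_0)$ with no lost endpoint is itself a limit arc. So any chord that occurs in no limit arc has a lost endpoint, and by \eqref{eq_pos} it contributes a nonnegative amount to $\langle X(v_0),m\rangle$. Summing \eqref{eq_split} over the limit arcs gives \eqref{eq_wall}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_chords}]
Applying Proposition \ref{prop_wall} to $U$ and to the opposite side $U'$, we obtain
\[
\langle X_U,m\rangle\leq\langle X(v_0),m\rangle\leq\langle X_{U'},m\rangle.
\]
Hence the jump of $X$ across $W\setminus W'$ makes a nonnegative contribution to its distributional divergence. By Proposition \ref{prop_open},
\begin{equation}\label{eq_dist}
\dv X\geq\tfrac32f-\tfrac12
\end{equation}
holds in the sense of distributions on $\R^n\setminus W'$. The $\eps$-neighborhood of $W'$ has locally volume $O(\eps^2)$, and $X$ is bounded. Cutoff functions with gradient $O(1/\eps)$ therefore extend \eqref{eq_dist} to all of $\R^n$.

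We test \eqref{eq_dist} with $\eta=e^{-|v|/4}$. Since $|X|\leq2f$, this gives
\[
\int\left(\tfrac32f-\tfrac12\right)\eta\leq-\int\langle X,\nabla\eta\rangle\leq\tfrac12\int f\eta,
\]
which is the assertion.
\end{proof}

\section{Filling estimate for all arcs}\label{sec_arcs}

We now deduce Theorem \ref{thm_fill}. By Lemma \ref{lem_alg} we may continue to assume that $K$ is algebraic. To use Theorem \ref{thm_chords}, we need to know that a random ray has a definite chance of meeting $\partial K$ soon. The proof of this fact is a local form of the Heintze-Karcher argument \cite{HeintzeKarcher}, in the manner of the measure estimates for contact sets in \cite{Savin}.

\begin{lemma}[Visibility]\label{lem_vis}
For every $a\in\Int K$, the set of $\theta\in S^{n-1}$ such that $a+t\theta\in\partial K$ for some $0<t\leq\frac32d(a)$ has measure at least $c$.
\end{lemma}

\begin{proof}
We will only use $H\geq0$, so we may assume that $a=0$ and $d(a)=1$. Consider the compact set
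\[
\mathcal N=\big\{(z,t)\in\partial K\times[\tfrac34,\tfrac54]\,:\,|z-t\nu(z)|\leq\tfrac14,\ \ d(z-t\nu(z))=t\big\},
\]
and let $E$ be its projection to $\partial K$. The map $(z,t)\mapsto z-t\nu(z)$ sends $\mathcal N$ onto $\overline B_{1/4}$. On $\mathcal N$ the principal curvatures satisfy $1-t\kappa_i\geq0$, so the Jacobian of this map is
\[
\prod_{i=1}^{n-1}(1-t\kappa_i)\leq\Big(1-\frac{tH}{n-1}\Big)^{n-1}\leq1.
\]
Thus $\mathcal H^{n-1}(E)\geq2|B_{1/4}|$.

Let $(z,t)\in\mathcal N$ and $y=z-t\nu(z)$. The open ball $B_t(y)$ lies in $\Int K$ and contains the origin. So $z$ is the first boundary point on its ray from the origin, and the radial projection $E\to S^{n-1}$ is injective. Since $|z|\leq\frac32$ and $\langle z,\nu\rangle=t+\langle y,\nu\rangle\geq\frac12$, its Jacobian $\langle z,\nu\rangle|z|^{-n}$ is at least $\frac12(\frac23)^n$. The lemma follows.
\end{proof}

For $p\in\Int K$ put $r_p=d(p)/10$. Choose $(a,\theta)$ uniformly in $B_{r_p}(p)\times S^{n-1}$, conditioned on the event that the ray from $a$ in direction $\theta$ meets $\partial K$ within distance $20r_p$. Since $d(a)\leq11r_p$, Lemma \ref{lem_vis} shows that this event has probability at least $c$. Let $z$ be the first boundary point on the ray. We call the polygonal curve with vertices $p,a,z$ the \emph{random exit path} $\beta_p$. It lies in $K$ and has length at most $21r_p$.

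\begin{proposition}\label{prop_step}
Let $p\in\Int K$ and $r=r_p$, and let $\tau$ be a curve of length at most $r$ from $p$ to a point $q$. If $\beta_p$ and $\beta_q$ are independent, then
\begin{equation}
\E\,\Fill(\beta_p^{-1}*\tau*\beta_q)\leq Cr\varphi(r).
\end{equation}
\end{proposition}

\begin{proof}
Note that $0.9\,r\leq r_q\leq1.1\,r$. Let $(a,\theta,z)$ and $(a',\theta',z')$ be the data of $\beta_p$ and $\beta_q$, and let $\sigma$ be the polygonal arc with vertices $z,a,a',z'$. The part of $\beta_p^{-1}*\tau*\beta_q$ between $a$ and $a'$ has length at most $4r$ and lies in the ball $B_{3r}(p)\subset\Int K$. Straightening it, we get
\begin{equation}\label{eq_straight}
\Fill(\beta_p^{-1}*\tau*\beta_q)\leq\Fill(\sigma)+Cr^2.
\end{equation}

Put $v=a-p$ and $u=a'-a$, so that $|v|\leq r$ and $|u|\leq4r$. Let $\gamma=\gamma_{u,\theta,\theta'}$ be the polygonal curve with vertices
\[
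p+20r\theta,\qquad p,\qquad p+u,\qquad p+u+20r_q\theta'.
\]
It does not depend on $v$, its length $\ell$ is at most $50r$, and $\sigma$ is a chord of $\gamma+v$. Hence the random variable $Q=\Fill(\sigma)^2/(50r)^3$ satisfies $e^Q-1\leq F(\sigma)$.

The joint law of $(v,u,\theta,\theta')$ has density at most $Cr^{-2n}$. By \eqref{eq_inradius} we have $e^{-|v|/4}\geq c$ for $|v|\leq r$. We integrate first in $v$, using Theorem \ref{thm_chords}, and then in the remaining variables. This gives
\[
\E\,(e^Q-1)\leq Cr^{-n}.
\]
By Jensen's inequality, $\E\,Q\leq\log(1+Cr^{-n})\leq C(1+|\log r|)$. The Cauchy-Schwarz inequality now yields $\E\,\Fill(\sigma)\leq Cr\varphi(r)$. Since $r\leq C\varphi(r)$ by \eqref{eq_inradius}, the claim follows from \eqref{eq_straight}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_fill}]
Let $\sigma$ be a nonconstant arc. Let $\psi_t$ be the flow of a smooth vector field on $K$ that equals $\nabla d$ near $\partial K$. For small $\eps>0$, the curve $\tau=\psi_\eps\circ\sigma$ lies in $\{d\geq\eps\}$, and its endpoints lie in $\{d=\eps\}$. Adding two normal segments of length $\eps$ turns it into an arc $\sigma_\eps$. As $\eps\to0$, we have
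\begin{equation}\label{eq_limits}
\Fill(\sigma_\eps)\to\Fill(\sigma),\qquad\int_\tau\varphi(d)\,ds\to\int_\sigma\varphi(d)\,ds.
\end{equation}

Divide $\tau$ into consecutive pieces $\tau_0,\ldots,\tau_{k-1}$, where $\tau_j$ runs from $p_j$ to $p_{j+1}$ and has length $r_j=r_{p_j}$, except that the last piece may be shorter. On $\tau_j$ we have $d\geq9r_j$. Therefore $r_{k-1}\leq\eps$, and
\begin{equation}\label{eq_sum}
\sum_{j=0}^{k-1}r_j\varphi(r_j)\leq\int_\tau\varphi(d)\,ds+\eps\varphi(\eps).
\end{equation}

At each $p_j$ insert a backtracking path $\beta_j*\beta_j^{-1}$, where $\beta_0,\ldots,\beta_k$ are independent random exit paths. This expresses $\sigma_\eps$ as the concatenation of the arcs $\beta_j^{-1}*\tau_j*\beta_{j+1}$ and two arcs of length at most $4\eps$. Taking expectations, and using Lemma \ref{lem_basic} and Proposition \ref{prop_step}, we obtain
\[
\Fill(\sigma_\eps)\leq C\sum_{j=0}^{k-1}r_j\varphi(r_j)+C_K\eps^2.
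\]
By \eqref{eq_sum} and \eqref{eq_limits}, estimate \eqref{eq_fill} follows in the limit $\eps\to0$.
\end{proof}

\begin{remark}[Optimality of the exponent]\label{rem_sharp}
For $0<\lambda<1$, all principal curvatures of the ellipsoid
\[
K=\{(x',x_n)\,:\,\lambda^{-2}|x'|^2+\lambda^{-4}x_n^2\leq1\}
\]
are at least one. Its short axis $\sigma$ has length $2\lambda^2$. Let $\zeta=x_n/(\lambda\sqrt{\lambda^2-|x'|^2})$, and let $\chi$ be a cutoff function supported in $B_{1/2}\subset\R^{n-1}$ with $\chi(0)=1$. The $1$-form $\chi(x'/\lambda)\,\mathrm d\zeta$ restricts to zero on $\partial K$ and has integral $2$ along $\sigma$. Its exterior derivative has norm at most $C\lambda^{-3}$ on $K$. Stokes' theorem gives $\Fill(\sigma)\geq c\lambda^3\geq cL(\sigma)^{3/2}$.
\end{remark}

\section{Small discs and small cycles}\label{sec_discs}

It remains to derive Theorem \ref{thm_discs} and its corollaries. We no longer assume that $K$ is algebraic.

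\begin{proof}[Proof of Theorem \ref{thm_discs}]
Represent a given class by a Lipschitz map $u:(D,\partial D)\to(K,\partial K)$. Triangulate $D$ so finely that $u$ has length at most one on every edge and area at most one on every triangle.

We define a homotopy of $u$ on the $1$-skeleton $D^{(1)}$, stationary on $\partial D$, as follows. Move each vertex to $\partial K$ along a shortest segment. By \eqref{eq_inradius}, an interior edge together with the segments at its two ends is an arc of length at most $2n-1$. By Theorem \ref{thm_fill}, the homotopy extends over this edge so that it ends in $\partial K$ and has area at most $C$.

For each triangle $\Delta$, let $u'|_\Delta$ be the disc formed by $u|_\Delta$ and the homotopy on $\partial\Delta$. These discs fit together to a map $u':D\to K$ that is homotopic to $u$ relative to $\partial D$. It sends $D^{(1)}$ into $\partial K$ and has area at most $1+3C$ on each triangle.

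The group $\pi_2(D,D^{(1)})$ is generated by the triangles, joined to the base point by paths in $D^{(1)}$. Consequently $[u]=[u']$ is a product of classes of the discs $u'|_\Delta$ and their inverses, joined to the base point by paths in $\partial K$. These paths add no area.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_compress}]
The kernel is the image of the boundary homomorphism $\pi_2(K,\partial K)\to\pi_1(\partial K)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_sys}]
Scale so that $\min H=1$. The pair $(K,\partial K)$ is $1$-connected by Lemma \ref{lem_basic}. By the relative Hurewicz theorem, $H_1(K,\partial K;\Z)=0$ and $\pi_2(K,\partial K)\to H_2(K,\partial K;\Z)$ is onto. Hence
\[
H_2(K,\partial K;G)=H_2(K,\partial K;\Z)\otimes G
\]
is generated by the discs from Theorem \ref{thm_discs}. At least one of them is nontrivial.
\end{proof}

For the last corollary we use rectifiable currents with integer multiplicities and finite mass $\M$, as in \cite{Federer}. A \emph{relative cycle} is such a current $T$ with $\spt T\subset K$ and $\spt\partial T\subset\partial K$.

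\begin{lemma}\label{lem_currents}
For every relative $1$-cycle $T$ there is a rectifiable $2$-current $R$ in $K$ with $\spt(T-\partial R)\subset\partial K$ and $\M(R)\leq C\,\M(T)^{5/4}$.
\end{lemma}

\begin{proof}
For a single arc this follows from \eqref{eq_fill2}. Next, consider a closed curve of length $L$ through a point $p$. If $L<d(p)$, then its cone over $p$ lies in $K$ and has area at most $L^2\leq CL^{5/4}$, by \eqref{eq_inradius}. Otherwise, adding a shortest segment from $p$ to $\partial K$ in both directions turns the curve into an arc of length at most $3L$.

If $\partial T$ has finite mass, then $T$ is a countable sum of arcs and closed curves whose lengths add up to $\M(T)$ \cite[4.2.25]{Federer}. In this case we add their fillings.

In general, we may assume that $T=T\res\Int K\neq0$. For almost every small $\eps$, the boundary of $T\res\{d>\eps\}$ has finite mass $N_\eps$, and $\int N_\eps\,d\eps\leq\M(T)$. So $\eps N_\eps\to0$ along a sequence $\eps\to0$. Joining these boundary points to $\partial K$ by normal segments, we get relative cycles $T_\eps$ to which the previous case applies. The difference $T-T_\eps$ is a relative cycle supported in $\{d\leq\eps\}$, and its mass tends to zero. The homotopy formula for the nearest point projection fills it, modulo $\partial K$, with mass tending to zero. Taking $\eps$ small enough proves the lemma.
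\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_min}]
Every class $\alpha\in H_2(K,\partial K;\Z)$ contains a relative cycle of least mass \cite[4.4.1 and 5.1.6]{Federer}; we denote this mass by $\|\alpha\|$. Only finitely many classes have $\|\alpha\|$ below a given bound. Indeed, the group is finitely generated, and the mass bounds the periods of closed $2$-forms with compact support in $\Int K$, which determine $\alpha$ up to torsion.

Call $\alpha\neq0$ \emph{irreducible} if it is not a sum $\alpha_1+\alpha_2$ with $\|\alpha_1\|,\|\alpha_2\|<\|\alpha\|$. By the proof of Corollary \ref{cor_sys} and induction on $\|\alpha\|$, the group is generated by irreducible classes with $\|\alpha\|\leq C$. Let $\Sigma$ be a minimizer in such a class, and let $A=\M(\Sigma)\leq C$. It remains to bound the diameter of $\spt\Sigma$.

Fix $p\in\spt\Sigma$ and put $A(r)=\M(\Sigma\res B_r(p))$, which is positive for $r>0$. For almost every $r$, the slice of $\Sigma$ by $\partial B_r(p)$ in $\Int K$ is a relative $1$-cycle of mass at most $A'(r)$. Let $R$ be its filling from Lemma \ref{lem_currents}. Then
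\[
\Sigma=\big(\Sigma\res B_r(p)-R\big)+\big(\Sigma\res(\R^n\setminus B_r(p))+R\big)
\]
is a sum of two relative cycles. By irreducibility, one of them has mass at least $A$. Hence
\begin{equation}
\min\{A(r),A-A(r)\}\leq\M(R)\leq CA'(r)^{5/4}.
\end{equation}
As long as $A(r)\leq A/2$, the monotone function $A(r)^{1/5}$ therefore has derivative at least $c$ almost everywhere. It follows that $A(r_0)>A/2$ for some $r_0=r_0(n)$. So any two balls of radius $r_0$ centered on $\spt\Sigma$ intersect, and the diameter of $\spt\Sigma$ is at most $2r_0$.
\end{proof}

\end{document}
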